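\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Inv}{{\rm Inv}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hfill\mbox{$\Box$}}

\title{On Cohomological Invariants of Spin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a central extension of an elementary abelian $2$-group by
$\mu_2$, with commutator form of rank $2m$. The mod $2$ cohomological
invariants of $G$ are shown to be detected on abelian subgroups, and
those of degree less than $m$ are classified. This is applied to
extraspecial groups and to spin groups. For every $n$ it determines the
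invariants of $\Spin_n$ in all but at most three degrees. Below degree
$\lfloor (n-1)/2\rfloor$ they are the divided powers of the Arason
invariant, and above degree $\lfloor n/2\rfloor+1$ there are none.
\end{abstract}

In the memoir \cite{G} Garibaldi, following Rost, determined the mod $2$
cohomological invariants of $\Spin_n$ for $n\leq 12$ and constructed
some for $n=13,14$. The method rests on parametrizations of torsors
which are special to small $n$. From $n=15$ on the essential dimension
of $\Spin_n$ grows exponentially \cite{BRV}. To our knowledge, the
invariants for general $n$ have been classified only in degrees $\leq3$,
by Rost (see \cite{GMS}). Garrel \cite{Ga} solved the stable form of the
problem, in which an invariant is required to be defined on all Witt
classes in $I^3$ at once. In this paper we solve the problem for each
fixed $n$, except in at most three degrees next to $n/2$. We obtain this
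from a general theorem on finite $2$-groups.

Let $k$ be an algebraically closed field of characteristic $\neq2$. For
a field $F\supset k$ we write $H^j(F)=H^j(F,\Z/2)$, and $(t)\in H^1(F)$
is the class of $t\in F^*$. Note that $(t)(t)=0$. If $G$ is an algebraic
group over $k$, then $\Inv^j(G)$ is the group of natural transformations
$H^1(-,G)\to H^j(-)$.

A quadratic form $q$ with trivial determinant and Hasse invariant has an
Arason invariant $e(q)\in H^3(F)$; in odd dimension we use
$q\perp\la1\ra$. Since $-1$ is a square, classes in $H^3(F)$ have
divided powers $\gamma_i$, given on a sum of symbols by the $i$-th
elementary symmetric function of the symbols (see \cite{V}).

Let $E_n\subset\F_2^n$ be the space of vectors of even weight, with the
alternating form $\la u,v\ra=\sum u_iv_i$. Now let $G$ be a central
extension of an $\F_2$-vector space $E$ by $\mu_2$. The commutator is an
alternating form on $E$, and we choose an isometric embedding of $E$ in
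some $E_n$. A $G$-torsor then gives $n$ square classes, and the diagonal
form with these entries has trivial determinant and Hasse invariant.
This defines $e\in\Inv^3(G)$. Let $P^*\subset\Inv^*(G)$ be the
subalgebra generated by the degree $1$ invariants coming from characters
of $E$. The general result reads as follows.

\begin{theorem}\label{main}
Let $1\to\mu_2\to G\to E\to1$ be a central extension of a finite
$\F_2$-vector space. Let $2m$ be the rank of the commutator form, and
$d$ the dimension of its maximal isotropic subspaces. Then

(a)\quad An invariant of $G$ which vanishes on every abelian subgroup is
zero.

(b)\quad If $j<m$, every element of $\Inv^j(G)$ is uniquely of the form
$\sum_i\gamma_i(e)\,p_i$ with $p_i\in P^{j-3i}$.

(c)\quad If $j>d$ and $G$ has no elementary abelian subgroup of rank
$j$, then $\Inv^j(G)=0$.
\end{theorem}

The most immediate application is to extraspecial groups, the case in
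which the commutator form is nondegenerate. Earlier work on these groups
\cite{TY} \cite{BBP} concerns the invariants which come from group
cohomology. Counting all invariants, we find

\begin{theorem}\label{extra}
Let $G$ be an extraspecial group of order $2^{2m+1}$. Then

(a)\quad For $j<m$,
$\displaystyle\dim\Inv^j(G)=\sum_{i\geq0}\left[\binom{2m}{j-3i}-\binom{2m}{j-3i-2}\right]$.

(b)\quad For $j>m+1$, $\Inv^j(G)=0$.
\end{theorem}

The principal application is to spin groups, whose torsors all reduce to
a finite subgroup of the above kind.

\begin{theorem}\label{spin}
Let $n\geq3$ and $m=\lfloor(n-1)/2\rfloor$. Then

(a)\quad For $j<m$, the group $\Inv^j(\Spin_n)$ has order $2$ and is
generated by $\gamma_{j/3}(e)$ if $3$ divides $j$. Otherwise it is zero.

(b)\quad For $j>\lfloor n/2\rfloor+1$, $\Inv^j(\Spin_n)=0$. The same
holds for $j=\lfloor n/2\rfloor+1$ unless $n\equiv0,\pm1\pmod 8$.

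(c)\quad In every degree, an invariant of $\Spin_n$ which vanishes on
all finite abelian subgroups is zero.
\end{theorem}

The bound in (a) is sharp, since for $9\leq n\leq12$ there are further
invariants of degree $m$ (see \cite{G}). We do not determine the groups
in the remaining degrees $m\leq j\leq\lfloor n/2\rfloor+1$.

The paper is organized in four sections. The first attaches to an
invariant a multilinear function, its symbol, and deduces Theorems
\ref{main} and \ref{extra} from two propositions. The second uses Chern
classes to show that an invariant is determined by its symbol. The third
classifies the possible symbols. The fourth proves Theorem \ref{spin}.

\section{Proof of the Main Theorem}\label{s1}

We use residues in the manner of Serre's part of \cite{GMS}. By
Faddeev's exact sequence, a class in $H^j(F(t))$ with no residues on
$\PP^1_F$ is constant. If the class ramifies only at rational points,
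then its residues sum to zero. It follows that an invariant of $\mu_2$
or $\mu_4$ defined over a field $F$ has the form
\begin{equation}\label{mu}
t\mapsto c_0+(t)\,c_1
\end{equation}
for unique $c_0,c_1\in H^*(F)$.

Let $E$ be a finite $\F_2$-vector space with an alternating form. For
$x=\sum v_i\otimes(t_i)$ in $H^1(F,E)=E\otimes H^1(F)$ put
$$\omega(x)=\sum_{i<l}\la v_i,v_l\ra\,(t_i)(t_l)\in H^2(F).$$
Let $X_E(F)=\{x\mid\omega(x)=0\}$, and let $\Inv^j(X_E)$ be the group of
natural transformations $X_E\to H^j$. In the situation of Theorem
\ref{main}, $\omega$ is the connecting map of the extension. So $X_E(F)$
is the set of orbits of $H^1(F,\mu_2)$ on $H^1(F,G)$.

A tuple $v=(v_1,\ldots,v_j)$ in $E$ is {\em isotropic} if its members
are pairwise orthogonal. Let $A^j(E)$ be the space of $\F_2$-valued
functions on isotropic $j$-tuples which are symmetric, vanish when two
arguments coincide, and are linear in each argument as it ranges over
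the orthogonal of the others. Such a function vanishes on dependent
tuples, and otherwise depends only on the span. The shuffle product
makes $A^*(E)$ an algebra. We call a function {\em polynomial} if it is
the restriction of an alternating multilinear form on $E$. These
functions form the subalgebra $P^*(E)$ generated by $A^1(E)$.

Let $I\in\Inv^j(X_E)$ and let $v$ be an isotropic $j$-tuple. Repeated
use of (\ref{mu}) gives
$$I\Bigl(\sum v_i\otimes(t_i)\Bigr)=\phi_I(v)\,(t_1)\cdots(t_j)$$
for a unique $\phi_I(v)\in\F_2$. We call $\phi_I$ the {\em symbol} of
$I$. It is clearly symmetric, and it vanishes if two arguments coincide.

To see that $\phi_I$ is multilinear, let
$x_0=\sum_{i<j}v_i\otimes(t_i)$ over $F=k(t_1,\ldots,t_{j-1})$, and let
$u,w$ be orthogonal to $v_1,\ldots,v_{j-1}$. Since $(t)(1-t)=0$, the
element
$$x=x_0+u\otimes(t)+w\otimes(1-t)$$
lies in $X_E(F(t))$. Passing to completions, we see that $I(x)$ is
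unramified away from $0,1,\infty$. Its residues at these points are
$(t_1)\cdots(t_{j-1})$ times the values of
$\phi_I(v_1,\ldots,v_{j-1},-)$ at $u$, $w$ and $u+w$. They sum to zero,
so $\phi_I\in A^j(E)$.

Products of invariants go to shuffle products, because for an isotropic
tuple of any length
$I(\sum v_i\otimes(t_i))=\sum_{|S|=j}\phi_I(v_S)\prod_{i\in S}(t_i)$.

Next we compute the symbol of $e$. For an isotropic tuple $v$ in $E_n$
the associated form has entries $a_l=\prod_i t_i^{v_{il}}$. In the Witt
ring $\la a_l\ra=\prod_i(1+v_{il}\la1,t_i\ra)$. Expanding and summing
over $l$, we find that the symbol of $e$ is
$$T(u,v,w)=\sum_l u_lv_lw_l .$$
This is a symmetric trilinear form satisfying
\begin{equation}\label{T}
T(u,u,v)=\la u,v\ra .
\end{equation}
The symbol of $\gamma_i(e)$ is the function $\gamma_i(T)$ obtained by
summing, over all partitions of the $3i$ arguments into triples, the
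product of the values of $T$ on the triples.

The next two statements are proved in \S\ref{s2} and \S\ref{s3}.

\begin{proposition}\label{inj}
The symbol map $\Inv^j(X_E)\to A^j(E)$ is injective for all $j$.
\end{proposition}

\begin{proposition}\label{alg}
Let the form on $E$ have rank $2m$, and let $T$ be a symmetric trilinear
form satisfying (\ref{T}). If $j<m$, every element of $A^j(E)$ is
uniquely of the form $\sum_i\gamma_i(T)\,p_i$ with $p_i\in P^{j-3i}(E)$.
\end{proposition}

\paragraph{Proof of Theorem \ref{main}.}
Let $I\in\Inv^j(G)$, and write $t\cdot\tau$ for the action of
$H^1(F,\mu_2)$ on torsors. By (\ref{mu}),
$$I(t\cdot\tau)=I(\tau)+(t)\,I_1(\tau)$$
with $I_1\in\Inv^{j-1}(G)$. Expanding $I(st\cdot\tau)$ in two ways gives
$I_1(s\cdot\tau)=I_1(\tau)$. So $I_1\in\Inv^{j-1}(X_E)$, and $I$ lies in
$\Inv^j(X_E)$ exactly when $I_1=0$.

For an isotropic tuple $v$, the element $\sum v_i\otimes(t_i)$ lifts to
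a torsor $\tau_v$ under the abelian group $G_v$, the preimage in $G$ of
the span of $v$. If $I$ vanishes on abelian subgroups, then $I_1$
therefore has zero symbol, and so $I_1=0$ by Proposition \ref{inj}. The
same reasoning then gives $I=0$. This proves (a).

Now let $v$ have length $j-1$, and suppose that some $g\in G$ with
$g^2=-1$ commutes with $G_v$. Multiplication is a homomorphism
$\mu_4\times G_v\to G$, where $\mu_4=\la g\ra$, so we get an invariant
$s\mapsto I(s\cdot\tau_v)$ of $\mu_4$. The inclusion $\mu_2\subset\mu_4$
induces $t\mapsto t^2$. Hence by (\ref{mu}) this invariant is constant
on $\mu_2$, that is, $\phi_{I_1}(v)=0$.

If $j\leq m$, such a $g$ always exists. Indeed there is a hyperbolic
plane orthogonal to $v$, and its preimage is nonabelian of order $8$.
Thus $\Inv^j(G)=\Inv^j(X_E)$, and (b) follows from Propositions
\ref{inj} and \ref{alg}.

Under the hypotheses of (c), the group $G_v$ of order $2^j$ attached to
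an independent tuple $v$ is not elementary abelian, so it contains such
a $g$. Again $I_1=0$. Then $I=0$ because $A^j(E)=0$. \qed

\medskip
We shall also need the following result of De Bruyn \cite{D}: in a
symplectic space of dimension $2m$ over any field, the products
$v_1\wedge\cdots\wedge v_i$ of isotropic $i$-tuples span a space of
dimension $\binom{2m}{i}-\binom{2m}{i-2}$, for $i\leq m$. For
nondegenerate $E$ this space is dual to $P^i(E)$. So Theorem \ref{extra}
follows from Theorem \ref{main}.

\section{Injectivity of the Symbol}\label{s2}

In this section we prove Proposition \ref{inj}. We divide the Chow
groups of a classifying variety by the cycles on which a given invariant
vanishes, much as Vishik \cite{Vi} divides by anisotropic cycles. We
then study the ideal of Chern classes annihilating the quotient. The
idea of treating an ideal one reflection at a time goes back to Demazure
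\cite{De} and to Kac and Peterson \cite{KP}.

Let $I\in\Inv^j(X_E)$ have zero symbol. We argue by induction on
$\dim E$, the case $E=0$ being trivial. So we may assume that
\begin{equation}\label{ind}
I\mbox{ vanishes on }X_{E'}\mbox{ for every proper subspace }E'\subset E .
\end{equation}
If $E=E'\oplus\F_2r$ with $r$ in the radical, then
$I(x'+r\otimes(t))=I(x')+(t)I'(x')$. Here $I'\in\Inv^{j-1}(X_{E'})$ has
zero symbol, so $I=0$. We may therefore suppose that $E$ is
nondegenerate, of dimension $2m>0$.

Let $V=(k^2)^{\otimes m}$. Let $\Gamma\subset\GL(V)$ be generated by the
scalars and by the matrices
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in each
factor. It is a central extension of $E$ by ${\mathbb G}_m$ with the
given commutator form, and $H^1(F,\Gamma)=X_E(F)$. We regard $I$ as an
invariant of $\Gamma$.

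\paragraph{Enlarging the group.}
Let $0\neq a\in E$, and choose $b$ with $\la a,b\ra=1$. Choose lifts
$\tilde a,\tilde b\in\Gamma$ with $\tilde a^2=1$. The torus
$D=k[\tilde a]^*$ is normalized by $\Gamma$. Put $\Gamma_a=D\Gamma$, so
that $\Gamma_a/D=E/\F_2a$.

This group acts by conjugation on the plane $W$ spanned by $\tilde b$
and $\tilde a\tilde b$. An element $\lambda+\mu\tilde a$ of $D$ acts as
left multiplication by
$(\lambda+\mu\tilde a)(\lambda-\mu\tilde a)^{-1}$, while $\Gamma$ acts
on the two basis vectors through the characters $\la-,b\ra$ and
$\la-,a+b\ra$. Hence $\PP(W)$ has two orbits. One is the open orbit of
$[\tilde b]$, with stabilizer $\Gamma$. The other is the pair of points
$[(1\pm\tilde a)\tilde b]$, permuted through the character $\la-,a\ra$.

We claim that $I$ is the restriction of an invariant $I_a$ of
$\Gamma_a$. The twist of $\PP(W)$ by a $\Gamma_a$-torsor over $F$ is
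$\PP^1_F$, and the reductions of the torsor to $\Gamma$ are the rational
points of the twisted open orbit. Reductions therefore exist, and we
must show that $I$ has the same value on all of them.

Let $x\in X_E(F)$ be one reduction. The reduction at the generic point
of $\PP^1_F$ has the same image in $H^1(-,E/\F_2a)$. So it is
$x'=x+a\otimes(g)$ for some rational function $g$. Consider the
completion $\kappa((\pi))$ at a closed point. If $g$ has even valuation,
then $x'$ is defined over $\kappa$, and $I(x')$ is unramified. Otherwise
$x'=x_0+a\otimes(\pi)$ with $x_0$ defined over $\kappa$. The residue of
$\omega(x')=0$ is then $\la x_0,a\ra$, so $x'$ lies in $X_{a^\perp}$. By
(\ref{ind}), $I(x')=0$ over the completion. Thus $I(x')$ has no residues
and is constant. Completing at rational points proves the claim.

By (\ref{ind}), $I_a$ vanishes on every torsor whose image under the
character $\la-,a\ra$ is trivial.

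\paragraph{A quotient of the Chow groups.}
Let $N=(V\setminus0)\times\GL(V)$. Put $X=N/\Gamma$ and $Y=N/\Gamma_a$.
Then $X$ is open in the projective bundle $\PP_Y(W)$. For a variety $Z$
over $Y$, call a subvariety {\em null} if $I_a$ vanishes on the induced
torsor over its function field. Let $h(Z)$ be the quotient of
$CH^*(Z)/2$ by the classes of null subvarieties. For $Z=X$ this depends
only on $I$, and not on $a$.

Flat pullback preserves the span of the null classes. So does proper
pushforward, since restriction to an extension of odd degree is
injective on $H^*$. So does the first Chern class of a line bundle.
Indeed its product with a null subvariety is pushed forward from a
divisor on the normalization, and the components of that divisor are
null by specialization. It follows that all Chern classes act on $h$,
and that the projective bundle formula holds for $h$.

Every subvariety of $\PP_Y(W)\setminus X$ is null, because the torsor on
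it has trivial image under $\la-,a\ra$. Let $y_v\in CH^1(X)/2$ be the
Chern class of the character $\la-,v\ra$. The tautological class of
$\PP_Y(W)$ restricts to $y_b$, and so
\begin{equation}\label{pb}
h(X)=h(\PP_Y(W))=h(Y)\oplus y_b\,h(Y).
\end{equation}

The polynomial ring $S={\rm Sym}(E)$ acts on $h(X)$, the generator $v$
acting as $y_v$; we denote this generator by $y_v$ too. Let $J\subset S$
be the annihilator of $h(X)$, a homogeneous ideal. Let $S_a$ be the
subring generated by $y_by_{a+b}$ and the $y_v$ with $v\in a^\perp$. It
is fixed by the transvection $s_a(v)=v+\la v,a\ra a$, and
$S=S_a\oplus y_bS_a$. The generators of $S_a$ are Chern classes of
representations of $\Gamma_a$, the first being $c_2(W)$. They therefore
preserve $h(Y)$, and (\ref{pb}) gives:

\medskip
(i)\quad If $f_0+y_bf_1\in J$ with $f_0,f_1\in S_a$, then
$f_0,f_1\in J$.
\medskip

Now $E$ acts on $\PP(V)$. The fixed locus of an element $a\neq0$
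consists of two disjoint linear spaces, permuted through $\la-,a\ra$. So
by (\ref{ind}) every subvariety of $X$ lying over such a fixed locus is
null. The remaining open part of $X$ maps to $U/E$, where
$U\subset\PP(V)$ is the locus on which $E$ acts freely, and there the
$y_v$ are pulled back from $U/E$. Since $\dim U/E=2^m-1$, we get:

\medskip
(ii)\quad $J$ contains all forms of degree $2^m$.

\paragraph{Proof of Proposition \ref{inj}.}
We show that (i) and (ii) force $J=S$. Put $q=2^m$, and identify $E$
with $\F_{q^2}$ carrying the form ${\rm Tr}_{\F_{q^2}/\F_2}(uv^q)$.
Multiplication by an element $\lambda$ of order $q+1$ is symplectic.
Hence there is a nonzero $\xi\in E^\vee\otimes\overline{\F}_2$ whose
orbit $\Omega$ under ${\rm Sp}(E)$ contains $\lambda\xi$.

Let $f\in J$ be a form of least degree which does not vanish identically
on $\Omega$. By (ii) it exists, and $\deg f\leq q$. For any $a\neq0$
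write $f=f_0+y_bf_1$ as in (i). Then $f_1\in J$ has smaller degree, so
it vanishes on $\Omega$. Thus $f|_\Omega=f_0|_\Omega$ is invariant under
$s_a$. The transvections generate ${\rm Sp}(E)$, so $f|_\Omega$ is a
nonzero constant. From $f(\lambda\xi)=f(\xi)$ we see that $q+1$ divides
$\deg f$. Therefore $f=1$.

So $h(X)=0$, which in codimension $0$ says that $I$ vanishes at the
generic point of $X$. The torsor there is versal, because $N$ is open in
a representation of $\Gamma$. An invariant vanishing on a versal torsor
is zero (\cite{GMS}, Serre's part, \S12). \qed

\section{Functions of Isotropic Subspaces}\label{s3}

In this section we prove Proposition \ref{alg}. Two forms satisfying
(\ref{T}) differ by an alternating form $p$. We have
$\gamma_i(T+p)=\sum_l\gamma_{i-l}(T)\gamma_l(p)$ with $\gamma_l(p)$
polynomial, so the choice of $T$ does not matter. If $R$ is the radical
of $E$, multilinearity gives
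$A^*(E)\cong\Lambda^*R^\vee\otimes A^*(E/R)$, and likewise for $P^*$. So
we assume throughout that $E$ is nondegenerate, of dimension $2m$.

For $\phi\in A^j(E)$ and an isotropic subspace $K$ of dimension $i$,
inserting a basis of $K$ gives
$\phi_K=\phi(K,-)\in A^{j-i}(K^\perp/K)$. For $j\geq3$ we say that
$\phi$ is {\em locally polynomial} if $\phi_K$ is polynomial whenever
$\dim K=j-3$. This property holds for polynomial functions. It is
inherited by restrictions to nondegenerate subspaces, and by the
$\phi_K$ of degree $\geq3$.

Write $E=H\perp E'$, where $H$ has a hyperbolic basis $a,b$ with
coordinates $x,y$. Call $\phi$ {\em normalized} if the restrictions of
$\phi$, $\phi(a,-)$ and $\phi(b,-)$ to $E'$ are zero. If these three
restrictions are polynomial, then $\phi$ can be normalized by
subtracting a polynomial function $p_0+xp_1+yp_2$. A normalized $\phi$
vanishes on all isotropic tuples in $a^\perp$.

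For $\ell,u\in E'$ put $u^\ell=u+\la\ell,u\ra a$. For normalized $\phi$
and an isotropic tuple $(u_i)$ in $E'$, define
$$\psi(\ell;u_1,\ldots,u_{j-1})=\phi(b+\ell,u_1^\ell,\ldots,u_{j-1}^\ell).$$
For fixed $\ell$ this lies in $A^{j-1}(E')$. Since $\phi$ vanishes on
$a^\perp$, it depends on $\ell$ only through the numbers
$\la\ell,u_i\ra$, and it is zero when they all vanish. Every isotropic
$j$-space not contained in $a^\perp$ has a basis
$b+\ell+\epsilon a,u_1^\ell,\ldots,u_{j-1}^\ell$, and the value of
$\phi$ on it is independent of $\epsilon$. So $\psi$ determines $\phi$.

\begin{lemma}\label{lin}
Let $\phi\in A^j(E)$ be normalized, with $2\leq j\leq m$.

(a)\quad If $j\geq3$ and $\phi$ is locally polynomial, then $\psi$ is
linear in $\ell$.

(b)\quad If $\psi$ is linear in $\ell$, then
$\psi(\ell;-)=\la\ell,-\ra\,\chi$ for some $\chi\in A^{j-2}(E')$. If
moreover $\chi$ is polynomial, then so is $\phi$.
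\end{lemma}

\paragraph{Proof.}
(a) Fix an isotropic $(j-1)$-space $U\subset E'$. We must show that
$\psi(-;U)$ sums to zero over every affine plane in $U^\vee$. Choose a
basis $(u_i)$ of $U$ such that the plane is obtained by varying the
first two coordinates. Represent its points by $\ell+c_1w_1+c_2w_2$,
where $\ell\perp u_1,u_2$ and $\la w_l,u_i\ra=\delta_{li}$. Let $K$ be
the span of the $u_i^\ell$ with $i\geq3$, and let $Q$ be an alternating
trilinear form on $K^\perp$ which represents $\phi_K$. The sum in
question is
$$\sum_{c_1,c_2}Q(b+\ell+c_1w_1+c_2w_2,\ u_1+c_1a,\ u_2+c_2a)
=Q(a,w_1,u_1)+Q(a,w_2,u_2).$$
This equals $Q(a,w_1+w_2,u_1+u_2)+Q(a,w_1,u_2)+Q(a,w_2,u_1)$. Each term
is a value of $\phi$ on an isotropic tuple in $a^\perp$, and so is zero.

(b) We have $\psi(\ell;u)=\la\ell,w(u)\ra$, where $w(u)$ is multilinear
and alternating in $u=(u_1,\ldots,u_{j-1})$ and lies in the span of $u$.
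Let $K\subset E'$ be isotropic of dimension $j-2$. Then $w(K,-)$ induces
an endomorphism of $K^\perp/K\neq0$ which preserves every line. This is
a scalar $\chi(K)$. So for independent $u_i$,
$$w(u)=\sum_i\chi(u_1,\ldots,\widehat{u_i},\ldots,u_{j-1})\,u_i .$$

Set $\chi=0$ on dependent tuples. To check that $\chi$ is multilinear,
take $K'$ isotropic of dimension $j-3$, and $r,s\in K'^\perp$
independent modulo $K'$. If $\la r,s\ra=0$, compare the coefficients of
$s$ in $w(K',r,s)=w(K',r+s,s)$. If $\la r,s\ra=1$, choose $z\notin K'$
orthogonal to $K',r,s$, which is possible since $j\leq m$. Then compare
the coefficients of $z$ in $w(K',r,z)+w(K',s,z)=w(K',r+s,z)$. In both
cases $\chi(K',r+s)=\chi(K',r)+\chi(K',s)$.

Finally, suppose that $\chi$ is represented by an alternating form. Then
$xy\chi$ is a normalized polynomial function with the same $\psi$ as
$\phi$, so it equals $\phi$. \qed

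\begin{lemma}\label{three}
We have $A^j(E)=P^j(E)$ for $j\leq2$. If $m\geq3$, then
$A^3(E)=P^3(E)\oplus\F_2T$.
\end{lemma}

\paragraph{Proof.}
The cases $j\leq1$ are clear, and $A^j(E)=0$ for $j>m$. We use induction
on $m$. For $j=2$ we may normalize $\phi$. Then $\psi(\ell;u)$ is a
function of $\la\ell,u\ra$ vanishing at $0$. It is therefore linear in
$\ell$, and Lemma \ref{lin}(b) applies.

Let $j=3\leq m$. By induction we can normalize $\phi-\epsilon T$ for
some $\epsilon\in\F_2$. Let $\psi$ belong to the normalized function.
For an isotropic plane $U\subset E'$, let $B(U)$ be the sum of the four
values of $\psi(-;U)$ on $U^\vee$.

We claim that $B$ is constant. Let $(u_1,u_2)$ and $(u_1,u_2')$ span
distinct isotropic planes. Choose $\ell_1,\ell_2$ whose products with
$(u_1,u_2,u_2')$ are $(1,0,0)$ and $(0,1,1)$. Sum the identity
$$\psi(\ell;u_1,u_2)+\psi(\ell;u_1,u_2')=\psi(\ell;u_1,u_2+u_2')$$
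over the span of $\ell_1,\ell_2$. The terms on the right cancel in
pairs, so $B$ agrees on the two planes. Any two isotropic planes are
joined by a chain of such steps, and the claim follows. By Lemma
\ref{lin}, $\phi-\epsilon T$ is polynomial if and only if $B=0$.

Suppose $m=3$. Write $E=H\perp H_1\perp H_2$, and take $T$ to be a
direct sum of forms on the three planes. Then $T$ is itself normalized.
For nonzero $u_i\in H_i$ its function $\psi$ is
$\la\ell,u_1\ra\la\ell,u_2\ra$, by (\ref{T}). So $T$ has $B=1$, and the
lemma holds in this case.

Suppose $m>3$. On every nondegenerate $6$-dimensional subspace
containing $H$, the coefficient of $T$ in the restriction of $\phi$ is
$\epsilon+B$. As $H$ was arbitrary, this coefficient agrees on any two
nondegenerate $6$-dimensional subspaces with a hyperbolic plane in
common. Take orthogonal hyperbolic planes $H_1,H_2,H_3\subset E'$. On
$H_1\perp H_2\perp H_3$ the coefficient is $\epsilon$, and on
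$H\perp H_1\perp H_2$ it is $\epsilon+B$. Hence $B=0$. \qed

\medskip
In particular, the coefficient of $T$ in an element of $A^3(E)$ can be
computed on any nondegenerate $6$-dimensional subspace.

\begin{lemma}\label{local}
A locally polynomial function is polynomial.
\end{lemma}

\paragraph{Proof.}
We use induction on $m$, and may assume $4\leq j\leq m$. By induction
$\phi$ can be normalized. By Lemma \ref{lin} it suffices to show that
$\chi$ is polynomial. For $j=4$ this is Lemma \ref{three}.

For $j\geq5$ it is enough, again by induction, to show that $\chi$ is
locally polynomial. Let $K\subset E'$ be isotropic of dimension $j-5$.
Inside $E'$ the space $K^\perp/K$ has dimension at least $8$. So we can
choose a hyperbolic pair $\ell,u$ and a nondegenerate $6$-dimensional
subspace $W$, orthogonal to each other and to $K$. On $W$ we have
$$\chi(K,-)=\psi(\ell;u,K,-)=\phi(b+\ell,u+a,K,-),$$
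which is polynomial by hypothesis. Hence $\chi_K$ is polynomial by Lemma
\ref{three}. \qed

\paragraph{Proof of Proposition \ref{alg}.}
For $j\leq2$ this is Lemma \ref{three}. Let $3\leq j<m$ and
$\phi\in A^j(E)$. For $K$ isotropic of dimension $j-3$, let
$(\delta\phi)(K)$ be the coefficient of $T$ in $\phi_K$, and set
$\delta\phi=0$ on dependent tuples.

This function is multilinear. Indeed, let $K'$ be isotropic of dimension
$j-4$ and let $r,s\in K'^\perp$. Since $j<m$, the space $K'^\perp/K'$
has dimension at least $10$. So there is a nondegenerate $6$-dimensional
subspace orthogonal to $K'$, $r$ and $s$. The values of $\delta\phi$ at
$(K',r)$, $(K',s)$ and $(K',r+s)$ can all be computed on this one
subspace, and so they sum to zero. By Lemma \ref{local} we obtain an
exact sequence
$$0\to P^j(E)\to A^j(E)\stackrel{\delta}{\longrightarrow}A^{j-3}(E).$$

It remains to check that $\delta(\gamma_i(T)\,p)=\gamma_{i-1}(T)\,p$ for
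$i\geq1$ and an alternating form $p$. Existence and uniqueness then
follow by induction on $j$.

The value of $\gamma_i(T)\,p$ at $(K,w_1,w_2,w_3)$ is a sum over
partitions of the arguments into $i$ triples and a block for $p$. The
partitions in which $w_1,w_2,w_3$ form one of the triples contribute
$(\gamma_{i-1}(T)\,p)(K)\cdot T(w_1,w_2,w_3)$. The others contribute a
symmetric trilinear form on $K^\perp$, which we claim is alternating.
Put $w_1=w_2$. The terms with these two arguments in different blocks
cancel in pairs. The terms with both in one block vanish, because $p$ is
alternating and $T(w_1,w_1,v)=\la w_1,v\ra=0$ for $v\in K$. This proves
the claim and the formula. \qed

\section{Spin Groups}\label{s4}

In this section we prove Theorem \ref{spin}. Let $G\subset\Spin_n$ be
the preimage of the group $E_n$ of diagonal matrices in ${\rm SO}_n$.
Its commutator form is the standard form on $E_n$, which has rank $2m$,
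with $d=\lfloor n/2\rfloor$. Every quadratic form is diagonalizable, and
the fibers of $H^1(F,\Spin_n)\to H^1(F,{\rm SO}_n)$ are orbits of
$H^1(F,\mu_2)$. So every $\Spin_n$-torsor reduces to $G$, and
$\Inv^*(\Spin_n)\subset\Inv^*(G)$. The next lemma is used to identify
this subalgebra.

\begin{lemma}\label{roots}
Let $p\in P^i(E_n)$ with $i\geq1$. If $p(v,-)=0$ for every vector $v$ of
weight $2$, then $p=0$.
\end{lemma}

\paragraph{Proof.}
Represent $p$ by an alternating form $Q$, and extend it to
$\overline E=E_n\otimes\overline{\F}_2$. Let $\Sigma$ be the set of
$v\in\overline E$ such that $Q$ vanishes on all isotropic $i$-tuples
beginning with $v$. By De Bruyn's result quoted in \S\ref{s1}, the span
of the exterior products of isotropic tuples commutes with extension of
scalars. Splitting off the radical shows that the same holds in
degenerate spaces such as $v^\perp$. So $\Sigma$ contains the vectors of
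weight $2$ and their multiples.

Let $v\in\Sigma$ and $c\in\overline{\F}_2$. The transvection
$u\mapsto u+c\la u,v\ra v$ preserves the values of $Q$ on isotropic
tuples $(u_1,\ldots,u_i)$. Indeed, after a change of basis we may assume
$u_2,\ldots,u_i\perp v$, and then the value changes by
$c\la u_1,v\ra Q(v,u_2,\ldots,u_i)=0$. So these transvections preserve
$\Sigma$.

Let $v_l$ be the vector supported on $\{l,l+1\}$, and $V_l$ the span of
$v_1,\ldots,v_l$ in $\overline E$. If $u\in\Sigma$ and
$\la u,v_{l+1}\ra\neq0$, then $u+cv_{l+1}\in\Sigma$ for all $c$. Since
$\la v_l,v_{l+1}\ra=1$, induction shows that $\Sigma\cap V_l$ is Zariski
dense in $V_l$. Thus $\Sigma$ is dense in $V_{n-1}=\overline E$.

The isotropic tuples whose first member lies outside the radical form a
fiber bundle over the complement of the radical. So $Q$ vanishes on all
of them, and by multilinearity on every isotropic tuple. \qed

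\paragraph{Proof of Theorem \ref{spin}.}
Part (c) follows from Theorem \ref{main}(a).

For (b), an abelian subgroup of $G$ has order at most $2^{d+1}$. The
lifts of a vector of weight $w$ have square $(-1)^{w/2}$. So an
elementary abelian subgroup of rank $d+1$ maps onto a doubly even binary
code of length $n$ and dimension $\lfloor n/2\rfloor$. It is classical
that such a code exists only for $n\equiv0,\pm1\pmod8$. Now apply
Theorem \ref{main}(c).

For (a), let $I\in\Inv^j(\Spin_n)$ with $0<j<m$. We saw in \S\ref{s1}
that its restriction to $G$ is unchanged by the action of
$H^1(F,\mu_2)$. So $I$ depends only on the underlying quadratic form.
Write its symbol as $\phi=\sum_i\gamma_i(T)\,p_i$, with $T$ the standard
form on $E_n$.

Let $v$ have weight $2$, say $v=(1,1,0,\ldots,0)$. Then
$v^\perp=\F_2v\oplus E_{n-2}$. If $x\in X_{v^\perp}(F)$, the form
attached to $x+v\otimes(t)$ is $\la ta_1,ta_1,a_3,\ldots,a_n\ra$. Its
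first two entries give a hyperbolic plane, so its isometry class is
independent of $t$. Hence $\phi(v,-)=0$. Also $T(v,u,w)=0$ for all
$u,w\in v^\perp$. Therefore
$$0=\phi(v,-)=\sum_i\gamma_i(T)\,p_i(v,-)\qquad\mbox{in }A^{j-1}(E_{n-2}).$$
The form on $E_{n-2}$ has rank $2(m-1)$, and $j-1<m-1$. So by the
uniqueness in Proposition \ref{alg} every $p_i(v,-)$ vanishes on
$E_{n-2}$, and hence on $v^\perp$. By Lemma \ref{roots}, every $p_i$ of
positive degree is zero.

Thus $I=0$, or else $3$ divides $j$ and $I=\gamma_{j/3}(e)$. Conversely
$\gamma_{j/3}(e)$ is an invariant of $\Spin_n$, and it is nonzero by
Theorem \ref{main}(b). \qed

\paragraph{Remark.}
The hypothesis $j<m$ was needed in \S\ref{s3} only to show that
$\delta\phi$ is multilinear. For nondegenerate $E$, the space $A^m(E)$
is dual to the universal embedding space of the binary symplectic dual
polar space. Its dimension is $(2^m+1)(2^{m-1}+1)/3$, by the theorem of
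Li \cite{L} and of Blokhuis and Brouwer \cite{BB}. Proposition \ref{inj}
therefore bounds $\dim\Inv^m(G)$ by this number when $G$ is
extraspecial. For $m=4$ the number is $51$, whereas the formula of
Theorem \ref{extra}(a) would give $50$. So Proposition \ref{alg} does
not extend to $j=m$.

\end{document}
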